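\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand\vp{\ensuremath{\mathsf{VP}}}
\newcommand\vpzero{\ensuremath{\mathsf{VP}^0}}
\newcommand\RR{\mathcal{R}}
\newcommand\GG{\mathcal{G}}
\newcommand\SM{\mathcal{A}}

\title{Arithmetic Circuits:\\ The Width of the Chasm at Depth Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koiran proved that $\vp$ families of degree $d$ have depth four circuits of size $n^{O(\sqrt d\log d)}$. The exponent was later lowered to $\sqrt d$, and to $d^{1/3}$ in characteristic zero.

We determine the best exponent, with no homogeneity or fan-in restriction on the depth four circuit. Over infinite fields of characteristic $p$ it is $\Theta(d^{1/3}+\sqrt{d/p})$, uniformly in $p$. It is $\Theta(\sqrt d)$ over any fixed field of positive characteristic, and $\Theta(d^{1/3})$ in characteristic zero. The lower bound $\sqrt{d/p}$ is elementary and holds for all polynomially bounded degrees. The lower bound $d^{1/3}$ is proved for $d\le\log n$ and uses the recent Euclidean pricing theorem of OpenAI. We also obtain:
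\begin{itemize}
\item[-] An elementary lower bound $n^{\Omega(d^{1/4})}$ at depth four in characteristic zero, for all polynomially bounded degrees.
\item[-] The best exponent for reduction to any other constant depth.
\end{itemize}
\end{abstract}

\section{Introduction}

Following Agrawal and Vinay~\cite{AV}, Koiran~\cite{Koi} showed that a $\vp$ family of degree $d$ has $\sum\prod\sum\prod$ circuits of size $n^{O(\sqrt d\log d)}$. Tavenas~\cite{Tav} improved this to $n^{O(\sqrt d)}$ over every field, and his bound is optimal if the new circuit must be homogeneous~\cite{FLMS,KS}. Without this requirement one can do better. In characteristic zero, it is a known consequence of the chasm at depth three of Gupta, Kamath, Kayal and Saptharishi~\cite{GKKS3} that size $n^{O(d^{1/3})}$ is enough at depth four.

How much further can the exponent be lowered, and does the answer really depend on the field? Fix a field $K$ of characteristic $p$, with the convention that $p=\infty$ in characteristic zero. Let $S_\Delta(n,d)$ be the least $s$ such that every polynomial of degree at most $d$ with a circuit of size at most $n$ has a circuit of depth $\Delta$ and size at most $s$. Our results for depth four are as follows.

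\begin{theorem}\label{main}
Let $n$ be large enough, let $1\le d\le n^{1/20}$, and let $\tau=\max(d^{1/3},\sqrt{d/p})$.
\begin{itemize}
\item[(i)] If $K$ is infinite then $S_4(n,d)\le n^{O(\tau)}$.
\item[(ii)] If $p<\infty$ then $S_4(n,d)\ge n^{\Omega(\sqrt{d/p})}$.
\item[(iii)] If $d\le\log n$ then $S_4(n,d)\ge n^{\Omega(\tau)}$.
\item[(iv)] If $p=\infty$ then $S_4(n,d)\ge n^{\Omega(d^{1/4})}$.
\end{itemize}
The implied constants do not depend on $K$.
\end{theorem}

Part (i) divides the exponent of Tavenas by $\sqrt p$, until it reaches its value in characteristic zero. For a fixed field this gains only a constant factor over the known exponents, and parts (ii) and (iii) show that nothing more can be gained: over every field we now know which functions of $d$ can replace $\sqrt d\log d$ in Koiran's theorem (Corollary~\ref{vpcor}).

Two limitations should be stated. First, part (iii) relies on a theorem from a recent preprint~\cite{Euclid}, quoted below as Theorem~\ref{price}. The other parts do not use it. Second, in characteristic zero our bounds match only for $d=O(\log n)$. For much larger degrees the exponent lies between $d^{1/4}$ and $d^{1/3}$, and we have not closed this gap. There is no such gap when $p\le d^{1/3}$.

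\subsection{Main Ideas and Comparison with Previous Work}

Superpolynomial lower bounds for unrestricted circuits of constant depth are due to Limaye, Srinivasan and Tavenas~\cite{LST}. They were improved in~\cite{BDS} and extended to all fields by Forbes~\cite{Forbes}. These bounds concern degrees around $\log n$, and at depth four their exponent is smaller than $d^{1/3}$. The lopsided rank method on which they rest is known to stop at $d^{1/4}$ for the relevant class of set-multilinear formulas~\cite{LST2}. Exponential bounds were known for homogeneous circuits of depth four~\cite{KLSS,KS} and five~\cite{KSap,Five}. Over small finite fields they were also known at depth three~\cite{GK,GR}, and at depth five under a fan-in restriction~\cite{ABT}. To our knowledge, parts (ii) and (iv) are the first exponential bounds for unrestricted depth four circuits over infinite fields.

One computation explains the role of the characteristic. The coefficient of $z_1\cdots z_b$ in $\ln(1+z_1+\cdots+z_b)$ is $\pm(b-1)!$, which is nonzero exactly when $b\le p$. As a result, a non-homogeneous product gate can do the work of two homogeneous product layers, provided that the lower one has fan-in at most $p$. This gives the upper bound. The construction is a variant of that of~\cite{GKKS3}, close in spirit to Kumar's use of a difference of two products~\cite{Kumar}.

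Conversely, modulo the squares of the variables a product gate can do no more than this. The identity that we use is the classical formula for cumulants. A closely related identity is used for set-multilinearization in~\cite{Forbes}, and Orzel~\cite{Orzel} has shown that products of affine forms lose power in positive characteristic, with a linear bound on the top fan-in.

In all our lower bounds we give weights to the variables, so that the hard polynomial $f$ has weight zero. We then show that a small shallow circuit puts $f$ in an ideal with few generators, all of weight far from zero. Weights for which no small set of variables is balanced come from~\cite{LST}; see also~\cite{AGKST}. To exclude such an ideal in high degree we use a Hilbert series. This is a weighted form of projected shifted partial derivatives~\cite{GKKS4,KLSS}, related also to the operator ranks of~\cite{Five}.

To reach $d^{1/3}$ we need two systems of weights at once, one for each of two product layers, and a rank argument lets them cancel each other. Euclidean prices allow us to put them in orthogonal directions. These prices come from the recent work of OpenAI on circuit lower bounds~\cite{Euclid,HC}. We know this work through the paper of Raz~\cite{Raz}. The tensor network in the proof of Proposition~\ref{lowprop} follows his Lemma~5.2, which he credits to OpenAI.

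\subsection{Organization of the paper}

Section~\ref{models} fixes the models and recalls the cumulant formula. The depth reduction is in Section~\ref{upper}. Section~\ref{ideals} prepares the lower bounds, and parts (ii) and (iv) of Theorem~\ref{main} are proved in Sections~\ref{charp} and~\ref{charzero}. Part (iii) is proved in Section~\ref{alldepths}, together with its analogue for every constant depth. Section~\ref{classes} translates the results to $\vp$ and $\vpzero$.

\section{Arithmetic Circuits and Cumulants}\label{models}

A general circuit has binary addition and multiplication gates, and its inputs are variables or constants from $K$. In a circuit of depth $\Delta$ the inputs form level $0$, and the other gates take their arguments from the preceding level, with any fan-in and with repetitions allowed. Levels of multiplication gates alternate with levels of addition gates, which compute arbitrary affine combinations. Level $\Delta$ is a single addition gate. In both models the size is the number of gates, inputs included. We write $\log$ for the binary logarithm.

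A sum of $\lceil n/2\rceil$ variables shows that $S_\Delta(n,d)\ge n/2$. To prove a bound $S_\Delta(n,d)\ge n^{\Omega(t)}$ we may therefore assume that $t$ exceeds any given constant, and we may lose a factor $n^{O(1)}$.

The same sequence of degrees governs our upper and lower bounds. Given $\Delta\ge3$ and an integer $t\ge1$, put $k=\lfloor(\Delta-1)/2\rfloor$, $b=\min(t,p)$ and
\begin{equation}\label{scales}
T_0=\begin{cases}t&\text{if $\Delta$ is even,}\\ 1&\text{if $\Delta$ is odd,}\end{cases}
\qquad T_{2i+1}=bT_{2i},\qquad T_{2i+2}=tT_{2i+1}.
\end{equation}
Thus $T_{2k}=t^{\lfloor\Delta/2\rfloor}\min(t,p)^k$. The real value of $t$ for which this expression equals $d$ is
\[
\tau_\Delta=\max\left(d^{1/(\Delta-1)},\ (d/p^k)^{1/\lfloor\Delta/2\rfloor}\right).
\]
In particular $\tau_4$ is the number $\tau$ of Theorem~\ref{main}.

We write $\pi\vdash S$ when $\pi$ is a partition of the set $S$ into nonempty blocks.

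\begin{lemma}\label{cumulant}
Let $q_B$, for $\emptyset\ne B\subseteq[N]$, be elements of a commutative ring such that $q_Bq_{B'}=0$ whenever $B\cap B'\neq\emptyset$. Then
\[
1+\sum_Bq_B=\prod_{S\ne\emptyset}(1+\kappa_S),\qquad\text{where}\quad
\kappa_S=\sum_{\pi\vdash S}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}q_B .
\]
\end{lemma}
\begin{proof}
It is enough to treat the quotient of $\mathbb Z[(q_B)]$ by the given monomial relations. This ring is torsion-free, so we may extend scalars to $\mathbb Q$. Expanding the logarithm gives $\ln(1+\sum_Bq_B)=\sum_S\kappa_S$. Since $\kappa_S^2=0$ we have $\exp\kappa_S=1+\kappa_S$.
\end{proof}

In characteristic $p$, only partitions with at most $p$ blocks contribute to the cumulant $\kappa_S$.

\section{From Circuits to Constant-Depth Circuits}\label{upper}

We start from the balanced circuits of~\cite{VSBR,AV}. The following statement describes the gates of the circuit given by Propositions~2 and~3 of~\cite{Tav}.

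\begin{proposition}\label{balanced}
Let $f$ have degree at most $d\le n$ and a circuit of size $n$. There is a set $\GG$ of $n^{O(1)}$ homogeneous polynomials, of degrees between $1$ and $d$, such that $f$ is an affine combination of elements of $\GG$ and the following holds. Every $g\in\GG$ of degree $\ell\ge2$ is a linear combination of products of degree $\ell$, each made of at most five elements of $\GG$ of degree at most $\ell/2$.
\end{proposition}

The next lemma is also essentially in~\cite{Tav}.

\begin{lemma}\label{expand}
Let $\theta\ge1$. Every $g\in\GG$ of degree $\ell>\theta$ is a polynomial of degree at most $15\ell/\theta-10$ in the elements of $\GG$ of degree at most $\theta$.
\end{lemma}
\begin{proof}
Use induction on $\ell$, and consider one of the products given by Proposition~\ref{balanced}. If none of its factors has degree larger than $\theta$, it contributes degree at most $5$. If exactly one has, it contributes at most $4+15\ell/(2\theta)-10$. Otherwise it contributes at most $3+15\ell/\theta-20$. Each of these is at most $15\ell/\theta-10$.
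\end{proof}

We now merge two product layers into one.

\begin{lemma}\label{merge}
Let $K$ be infinite and $1\le b\le p$. Put $N=am2^{b-1}$. The polynomial
\[
P=\prod_{i=1}^a\sum_{j=1}^m z_{ij1}\cdots z_{ijb}
\]
is a linear combination of $2^a(N+1)$ products of at most $N$ affine forms.
\end{lemma}
\begin{proof}
Consider the power series with integer coefficients
\[
F(z_1,\ldots,z_b)=\prod_{S\subseteq[b]}\Big(1+\sum_{l\in S}z_l\Big)^{(-1)^{b-|S|}}.
\]
If one variable is set to $0$, the factors cancel in pairs. Hence $F=1+cz_1\cdots z_b+\cdots$, where the omitted terms have degree larger than $b$. The integer $c$ is also the coefficient of $z_1\cdots z_b$ in $\ln F$. Only $S=[b]$ contributes to it, so $c=(-1)^{b-1}(b-1)!$. This is nonzero in $K$.

Write $\prod_jF(z_{ij1},\ldots,z_{ijb})=A_i/B_i$, where $A_i$ and $B_i$ are products of $m2^{b-1}$ affine forms with constant term $1$. The lowest homogeneous component of $A_i-B_i=B_i(A_i/B_i-1)$ is $c\sum_jz_{ij1}\cdots z_{ijb}$. Therefore $c^aP$ is a homogeneous component of $\Phi=\prod_i(A_i-B_i)$. Now $\Phi$ is a signed sum of $2^a$ products of $N$ affine forms. By interpolation, each of its homogeneous components is a linear combination of the polynomials $\Phi(\xi z)$ for $N+1$ distinct values $\xi\in K$.
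\end{proof}

\begin{theorem}\label{upperthm}
Let $K$ be infinite, let $\Delta\ge3$ be a constant and let $d\le n$. Then $S_\Delta(n,d)\le n^{O(\tau_\Delta)}$.
\end{theorem}
\begin{proof}
Take $t=\lceil\tau_\Delta\rceil$ in (\ref{scales}), so that $T_{2k}\ge d$. We show by induction on $i\le k$ that all elements of $\GG$ of degree at most $T_{2i}$ can be computed by addition gates at level $\Delta-2k+2i$ of a circuit of size $n^{O(t)}$. For $i=0$ these elements are linear forms if $\Delta$ is odd, and sums of at most $(n+1)^t$ monomials if $\Delta$ is even.

Let $\theta=\max(1,b/15)\,T_{2i}$. By Lemma~\ref{expand}, an element $g$ of degree at most $T_{2i+2}$ is a polynomial of degree at most $225t$ in the elements of degree at most $\theta$. Each of these is a polynomial of degree at most $b$ in the elements of degree at most $T_{2i}$; this is trivial if $b\le15$, and is Lemma~\ref{expand} otherwise. Padding with constants, we see that $g$ is a linear combination of $n^{O(t)}$ instances of the polynomial $P$ of Lemma~\ref{merge}, with $a=225t$ and $m=n^{O(b)}$.

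Hence $g$ is a linear combination of $n^{O(t)}$ products of $n^{O(t)}$ affine forms in elements that are already computed. An affine form in the addition gates of a level can be computed by one more addition gate at that same level. We therefore need only two new levels. The case $i=k$ gives a circuit for $f$.
\end{proof}

\begin{remark}\label{anyfield}
If we run this proof with $b=1$, Lemma~\ref{merge} is not needed. This gives back the known bound $S_\Delta(n,d)\le n^{O(d^{1/\lfloor\Delta/2\rfloor})}$ over every field, finite or not.
\end{remark}

\section{From Constant-Depth Circuits to Ideals}\label{ideals}

Our hard polynomials are defined over the prime field, so for the lower bounds we may assume that $K$ is algebraically closed. We work in the ring
\[
\RR=K[z_1,\ldots,z_N]/(z_1^2,\ldots,z_N^2),
\]
whose elements we identify with multilinear polynomials. Given $f(z_1,\ldots,z_N)$, let $f^{[L]}$ be obtained by replacing each $z_i$ by a sum of $L$ new variables.

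\begin{lemma}\label{normal}
Let $f\ne0$ and $L\ge2$. Suppose that $f^{[L]}$ has a circuit of depth $\Delta$ and size $s\le L^t$. Then for some $c\in K^N$, a nonzero scalar multiple of $f(z+c)$ is computed in $\RR$ by at most $s$ gates, arranged in $k+1$ addition levels separated by $k$ multiplication levels. Every gate has constant term $1$, and the gates of the lowest addition level are polynomials of degree at most $T_0$.
\end{lemma}
\begin{proof}
For each $i$, choose at random one of the $L$ variables that replace $z_i$, rename it $z_i$, and set the others to $0$. The circuit now computes $f$. If $\Delta$ is even, the gates at level $1$ are monomials. One that contains more than $t$ distinct variables survives with probability at most $L^{-t-1}$. We fix a choice for which none of them survives.

Delete the gates that compute $0$, and pick a point $c$ where no other gate vanishes. Substitute $z+c$ for $z$, and divide each gate by its value at $c$, adjusting the coefficients of the addition gates. If $\Delta$ is even, a gate at level $1$ depends on at most $t$ variables. Its degree in $\RR$ is therefore at most $t$, and the same is true at level $2$. If $\Delta$ is odd, the gates at level $1$ are affine.
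\end{proof}

Suppose that $\Delta\in\{3,4\}$ and that $f$ is multilinear and homogeneous of degree $d_0\ge1$. Since $f$ is the component of degree $d_0$ of $f(z+c)$, the lemma then says:
\begin{itemize}
\item[$(*)$] There are $Q_1,\ldots,Q_s\in\RR$, with constant term $1$ and degree at most $T_0$, such that $f$ is a linear combination of the components of degree $d_0$ of at most $s$ products of powers of the $Q_j$.
\end{itemize}

We now define our complexity measure. Give each variable a real weight $w(z_i)$. The weight of a monomial is the sum of the weights of its variables. An element $g$ is \emph{isobaric} of weight $w(g)$ if all its monomials have this weight. For a subspace $V=\bigoplus_\theta V_\theta$ of $\RR$, graded by weight, put
\[
\mu(V)=\frac{\sum_\theta e^{-\theta}\dim V_\theta}{\prod_i(1+e^{-w(z_i)})}.
\]
Then $\mu(\RR)=1$, and $\mu$ is monotone, subadditive, and multiplicative under tensor products over disjoint sets of variables. For an isobaric $g$ we put $\rho(g)=\mu(g\RR)$. Unused variables do not affect $\rho(g)$, and $\rho(gg')=\rho(g)\rho(g')$ when $g$ and $g'$ have no variable in common. For a single variable, $\rho(z)=1/(1+e^{w(z)})$.

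\begin{lemma}\label{generators}
Let $f$ be isobaric of weight $0$. If $f$ lies in an ideal generated by $m$ isobaric elements $A_j$ with $|w(A_j)|\ge\theta$, then $\rho(f)\le me^{-\theta}$.
\end{lemma}
\begin{proof}
Multiplication by an isobaric $g$ shifts weights by $w(g)$, so $\rho(g)\le e^{-w(g)}$. We can write $f=\sum_jA_jB_j$ with $B_j$ isobaric of weight $-w(A_j)$. One of the two factors has weight at least $\theta$, so $\mu(A_jB_j\RR)\le e^{-\theta}$. Finally $f\RR\subseteq\sum_jA_jB_j\RR$.
\end{proof}

In the next two sections there are two kinds of variables, called $x$ and $y$, and the weight of a variable depends only on its kind. Bihomogeneous polynomials are then isobaric. Say that $g$ has \emph{slope} $\eta>0$ if either all its monomials $v$ satisfy $w(v)\ge\eta\deg v$, or all satisfy $w(v)\le-\eta\deg v$. We will use the following observation.
\begin{itemize}
\item[$(**)$] Let $g$ and $g'$ have slope $\eta$. The components of $gg'$ of degree between $\ell$ and $d_0$ lie in the ideal generated by the bihomogeneous components of $g$ and $g'$ of degree between $\ell/2$ and $d_0$. There are at most $2(d_0+1)^2$ such generators, and their weights are at least $\eta\ell/2$ in absolute value.
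\end{itemize}

We also need an easy polynomial for which $\rho(g)$ is close to $e^{-w(g)}$. Let $E_D$ be the elementary symmetric polynomial of degree $D$ in $M=25D^2$ variables $y_1,\ldots,y_M$.

\begin{lemma}\label{elementary}
If each $y_i$ has weight $\eta\ge1/D$ then $\rho(E_D)\ge e^{-D\eta}/(4D)$, over every field.
\end{lemma}
\begin{proof}
Let $j\le(M-D)/2$. We first show that multiplication by $E_D$, from degree $j$ to degree $j+D$, has rank at least $\binom Mj-\binom M{j-1}$. This is a weak form of Wilson's rank formula~\cite{Wilson}. The transposed map $\partial$ sends a monomial to the sum of its divisors of degree $j$.

By the ballot theorem there are $\binom Mj-\binom M{j-1}$ subsets $\{b_1<\cdots<b_j\}$ of $[M]$ with $b_i\ge2i$ for all $i$. For each of them we can choose distinct indices $a_i<b_i$ outside the subset, and a set $C$ of $D$ further indices. Then
\[
\partial\Big(\prod_{l\in C}y_l\prod_{i=1}^j(y_{b_i}-y_{a_i})\Big)=\prod_{i=1}^j(y_{b_i}-y_{a_i}),
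\]
because the contributions to a monomial that misses a pair $\{a_i,b_i\}$ cancel out. The right-hand sides have distinct leading monomials $y_{b_1}\cdots y_{b_j}$, and the rank bound follows.

Put $\zeta=e^{-\eta}$, and let $X$ be binomial with parameters $M$ and $q=\zeta/(1+\zeta)$. Then
\[
\rho(E_D)\ge\sum_{j\le(M-D)/2}\left(\binom Mj-\binom M{j-1}\right)\frac{\zeta^{j+D}}{(1+\zeta)^M}
\ge\zeta^D(1-\zeta)\Pr\Big[X\le\frac{M-D}2\Big].
\]
We have $1-\zeta\ge1/(2D)$ and $\frac12-q=\frac12\tanh\frac\eta2\ge1/(5D)$. So $(M-D)/2$ exceeds the mean of $X$ by at least $9D/2$, while the standard deviation is at most $5D/2$. By Chebyshev's inequality the probability is at least $1/2$.
\end{proof}

The basic block of the next two sections is the polynomial
\[
U=\sum_{a=1}^Lx_a\,E_D(y_{a,1},\ldots,y_{a,M}).
\]
The usual recurrence computes $E_D$ with $O(MD)$ gates. For $D\le L$, the polynomial $U^{[L]}$ therefore has a circuit of size $O(D^2L^2)$.

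\section{Lower Bounds in Positive Characteristic}\label{charp}

\begin{proposition}\label{pprop}
Let $p<\infty$, $\Delta\in\{3,4\}$, $L\ge3$ and $D=2pT_0$. Let $f$ be the product of $t$ copies of $U$ on disjoint variables, and let $d_0=t(D+1)$ be its degree. If $f^{[L]}$ has a circuit of depth $\Delta$ and size $s\le L^t$, then
\[
2s(d_0+1)^2\ge\left(\frac{\sqrt L}{24D}\right)^t.
\]
\end{proposition}
\begin{proof}
Give weight $\eta=(\ln L)/D$ to the $y$ variables and weight $-D\eta$ to the $x$ variables. Then $f$ has weight $0$.

We first bound $\rho(f)$ from below. Multiplying $U$ by all its $x$ variables except $x_a$ gives $x_1\cdots x_LE_D(y_a)$. Hence $U\RR$ contains $x_1\cdots x_L\cdot I$, where $I$ is the ideal generated by $E_D(y_1),\ldots,E_D(y_L)$ in the $y$ variables. The quotient by $I$ is a tensor product of $L$ quotients, so Lemma~\ref{elementary} gives
\[
\rho(U)\ge\Big(\frac L{L+1}\Big)^L\left(1-\Big(1-\frac1{4DL}\Big)^L\right)\ge\frac13\cdot\frac1{8D}.
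\]
Thus $\rho(f)\ge(24D)^{-t}$.

Now consider the polynomials $Q_j$ of $(*)$. Apply Lemma~\ref{cumulant}, taking for $q_B$ the term of $Q_j$ whose set of variables is $B$. A partition that contributes to $\kappa_S$ has at most $p$ blocks, each of size at most $T_0$. Hence each $Q_j$, and so each product in $(*)$, is a product of binomials $1+cv$ where $v$ is a monomial of degree at most $pT_0=D/2$.

If $v$ contains no $x$ variable then $w(v)=\eta\deg v$. Otherwise $w(v)\le\eta(\deg v-D)\le-\eta\deg v$. Grouping the binomials accordingly, we write each product in $(*)$ as $gg'$ where $g$ and $g'$ have slope $\eta$. By $(**)$, $f$ lies in an ideal with at most $2s(d_0+1)^2$ isobaric generators, of absolute weight at least $\eta d_0/2\ge(t/2)\ln L$. Lemma~\ref{generators} gives $\rho(f)\le2s(d_0+1)^2L^{-t/2}$.
\end{proof}

\begin{theorem}\label{pthm}
If $p<\infty$, $n$ is large enough and $d\le n^{1/20}$, then
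\[
S_4(n,d)\ge n^{\Omega(\sqrt{d/p})}\qquad\text{and}\qquad S_3(n,d)\ge n^{\Omega(d/p)}.
\]
\end{theorem}
\begin{proof}
Apply Proposition~\ref{pprop} with $L=\lfloor n^{1/4}\rfloor$. Take $t=\lfloor\sqrt{d/(3p)}\rfloor$ for depth four and $t=\lfloor d/(3p)\rfloor$ for depth three. In both cases $d_0\le3ptT_0\le d$, and $f^{[L]}$ has a circuit of size $O(d^2L^2)\le n$. Moreover $\sqrt L/(24D)\ge n^{1/20}$. So either $s>L^t$ or $s\ge n^{t/20-O(1)}$.
\end{proof}

In particular there is no chasm at depth three over any fixed field of positive characteristic, even an algebraically closed one. Expanding into monomials is optimal there, up to a constant factor in the exponent.

\section{A Lower Bound in Characteristic Zero}\label{charzero}

In this section $p=\infty$. Cumulants of high degree no longer vanish, but we can put them in the ideal. This calls for a hard polynomial with two levels of blocks, each with $\rho$ close to $1$.

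\begin{lemma}\label{copies}
Let $g\neq0$ be isobaric, with $w(g)\le0$ and $g^2=0$. The sum $G$ of $L$ copies of $g$ on disjoint variables satisfies $\rho(G)\ge1-(L\rho(g))^{-1/2}$.
\end{lemma}
\begin{proof}
The ring $\RR$ on the variables of $g$ has an isobaric basis made of pairs $(v,gv)$ and of single vectors killed by $g$. The pairs span a space of measure $\alpha\ge\rho(g)$. The $L$-th tensor power of this ring is a direct sum of $G$-invariant subspaces, one for each choice of a pair or a single vector in every factor. Pick one of these subspaces with probability equal to its measure. The number $m$ of pairs chosen is binomial with parameters $L$ and $\alpha$.

The subspace has a basis indexed by the subsets of $[m]$, and $G$ sends a subset to the sum of its supersets with one more element. A subset of size $j$ carries a fraction $q^j(1-q)^{m-j}$ of the measure, where $q=1/(1+e^{w(g)})\ge1/2$. In characteristic zero, inclusion matrices have full rank~\cite{Gottlieb}. So in size $j$ the cokernel of $G$ has dimension $\binom mj-\binom m{j-1}$ if $j\le m/2$, and $0$ otherwise. The cokernel therefore carries a fraction at most
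\[
2^{-m}\binom m{\lfloor m/2\rfloor}\le(m+1)^{-1/2}
\]
of the measure. We conclude with Jensen's inequality and $\mathbb E[1/(m+1)]\le1/(L\alpha)$.
\end{proof}

\begin{theorem}\label{zerothm}
If $p=\infty$, $n$ is large enough and $d\le n^{1/20}$, then $S_4(n,d)\ge n^{\Omega(d^{1/4})}$.
\end{theorem}
\begin{proof}
Let $t=\lfloor(d/32)^{1/4}\rfloor$, $D=2t$ and $L=\lfloor n^{1/4}\rfloor$. Put
\[
V=\sum_{a=1}^Ly'_a\,U_{a,1}\cdots U_{a,D},
\]
where the $U_{a,i}$ are copies of $U$ on disjoint variables and the $y'_a$ are new variables of kind $y$. Let $f$ be the product of $D^2$ copies of $V$ on disjoint variables. Its degree is $d_0=D^2(D^2+D+1)\le2D^4\le d$, and $f^{[L]}$ has a circuit of size $O(D^5L^3)\le n$.

Define $\epsilon$ by $e^{D^2\epsilon}=\sqrt L$. Give weight $D\epsilon$ to the $y$ variables and $-(D^2+1)\epsilon$ to the $x$ variables. Then $U$ has weight $-\epsilon$, while $V$ and $f$ have weight $0$.

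The summands of $U$ and $V$ have square zero, since each is divisible by a variable. By Lemma~\ref{elementary}, a summand of $U$ has $\rho\ge1/(8D\sqrt L)$. Lemma~\ref{copies} gives $\rho(U)\ge1-\sqrt{8D}\,L^{-1/4}$. Since $D^2=o(L^{1/4})$, a summand of $V$ has $\rho\ge1/(4\sqrt L)$. A second application gives $\rho(V)\ge1-2L^{-1/4}$. Hence $\rho(f)\ge1/2$.

Let $v$ be a monomial with $i$ variables of kind $x$ and $j$ of kind $y$, so that $w(v)/\epsilon=D(j-Di)-i$. We claim that
\begin{align}
|w(v)|&\ge D\epsilon\deg v&&\text{if }\deg v\le D/2,\label{fine}\\
|w(v)|&\ge\frac{\epsilon}{D+1}\deg v&&\text{if }\deg v\le D^2/2.\label{coarse}
\end{align}
In (\ref{fine}) there is equality if $i=0$, and $w(v)\le-D^2\epsilon/2$ if $i\ge1$. For (\ref{coarse}), if $j\le Di$ then $w(v)\le-i\epsilon$ and $\deg v\le(D+1)i$. If $j>Di$ then $i<D/2$, so $w(v)\ge(D-i)\epsilon>D\epsilon/2$. This proves the claim.

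Suppose that $f^{[L]}$ has a depth four circuit of size $s\le L^t$, and apply $(*)$. We compute modulo the terms of degree larger than $d_0$. By (\ref{fine}) we can write $Q_j=1+Q_j^++Q_j^-$, where $Q_j^+$ and $Q_j^-$ have slope $D\epsilon$, as do all their powers. Let $J$ be generated by the bihomogeneous components of degree between $D^2/4$ and $d_0$ of the powers $(Q_j^\pm)^l$, for $l\le d_0$. There are at most $2sd_0(d_0+1)^2$ generators, of absolute weight at least $D^3\epsilon/4$. Since $\ln Q_j$ is a linear combination of products $(Q_j^+)^l(Q_j^-)^{l'}$, its components of degree larger than $D^2/2$ lie in $J$ by $(**)$.

A product in $(*)$ is of the form $\exp G$, where $G$ is a linear combination of the $\ln Q_j$. Modulo $J$ we may truncate $G$ at degree $D^2/2$. Split the truncation as $G^++G^-$ according to the sign of the weight. The product becomes $\exp(G^+)\exp(G^-)$, and both factors have slope $\epsilon/(D+1)$ by (\ref{coarse}). Now apply $(**)$ again. After adding to $J$ at most $2s(d_0+1)^2$ generators, of absolute weight at least $\epsilon d_0/(2D+2)\ge D^3\epsilon/2$, we obtain an ideal that contains $f$. By Lemma~\ref{generators},
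\[
\frac12\le2s(d_0+1)^3e^{-D^3\epsilon/4}=2s(d_0+1)^3L^{-t/4}.
\]
Hence $s\ge n^{\Omega(t)}$.
\end{proof}

\section{The Optimal Exponent at Every Depth}\label{alldepths}

A \emph{placed tensor} is a tensor over $K$ in which each index is assigned a point of $\mathbb R^h$, called its site. Several indices may have the same site. A \emph{wire} of dimension $q$ is the $q\times q$ identity matrix. The following is the Euclidean pricing theorem of OpenAI~\cite{Euclid}, in the form given by Raz (\cite{Raz}, Definition~4.6 and Theorem~2).

\begin{theorem}\label{price}
For every field and every $h\ge1$ there is a function $H$ on placed tensors, real on nonzero tensors and equal to $-\infty$ on zero tensors, with the following properties.
\begin{itemize}
\item[(a)] $H(T\otimes T')=H(T)+H(T')$ for tensors with disjoint sets of indices.
\item[(b)] $H$ does not increase when a linear map is applied to the tensor product of all the factors at one site. It does not change when a one-dimensional factor is inserted or deleted.
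\item[(c)] A wire of dimension $q$ between sites $u$ and $v$ has price $\|u-v\|\log q$.
\item[(d)] If $T_1,\ldots,T_m$ have the same format and the same placement, with set of sites $Y$, then $H(\sum_jT_j)\le\max_jH(T_j)+\delta(Y)\log m$. Here $\delta(Y)=\sqrt{2\pi}\,\mathbb E\max_{y\in Y}\langle\gamma,y\rangle$ for a standard Gaussian vector $\gamma$.
\end{itemize}
\end{theorem}

Fix $\Delta\ge3$ and $t\ge2$, and recall the degrees $T_i$ from (\ref{scales}). Put $h=2k$ and $d_0=2T_h$, and let $\lambda$ be a positive multiple of $d_0$. We build a multigraph on $[d_0]$ with edges of colours $0,\ldots,h-1$. For colour $i$, cut $[d_0]$ into intervals of length $2T_i$. The first vertex of each interval is an \emph{$i$-head}. Join it to every other vertex of its interval by an edge of colour $i$, which carries $\lambda/(2T_i)$ bits. The total number $W$ of bits is at most $\sum_id_0\lambda/(2T_i)\le d_0\lambda/T_0$.

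There is a variable $z_{v,\sigma}$ for each vertex $v$ and each assignment $\sigma$ of values to the bits of the edges at $v$. Our hard polynomial is
\[
f=\sum_{\omega\in\{0,1\}^W}\ \prod_{v=1}^{d_0}z_{v,\omega|v},
\]
where $\omega|v$ is the restriction of $\omega$ to the edges at $v$. At most $h\lambda$ bits meet any vertex, and at most $h\lambda$ bits cross the gap between two consecutive vertices. Reading the vertices in order gives a branching program of width $2^{h\lambda}$ for $f$, and a circuit of size $O(d_02^{h\lambda}(2^{h\lambda}+L))$ for $f^{[L]}$.

For $S\subseteq[d_0]$ put
\[
w_i(S)=\#\{i\text{-heads in }S\}-\frac{|S|}{2T_i}.
\]
Among the ends of edges of colour $i$ that lie in $S$, the number $\lambda w_i(S)$ counts the bits at head ends minus the bits at the other ends. Call $S$ \emph{unbalanced} if $|w_i(S)|\ge t/4$ for some $i$.

\begin{lemma}\label{unbalanced}
Let $i<h$, and let $\pi$ be a partition of a set of size larger than $tT_i$ into blocks of size at most $T_i$. Then some union of blocks of $\pi$ is unbalanced.
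\end{lemma}
\begin{proof}
For a block $B$ we have $|B|/(2T_i)\le1/2$, so $|w_i(B)|\ge|B|/(2T_i)$. Thus $\sum_B|w_i(B)|>t/2$. Take the union of the blocks with $w_i>0$, or the union of those with $w_i<0$.
\end{proof}

Let $\SM$ be the quotient of $\RR$ by all the products $z_{v,\sigma}z_{v,\sigma'}$. It is the direct sum of the spaces $\SM_S$ of polynomials that are set-multilinear in the vertices of $S$. We write $g_S$ for the component of $g$ in $\SM_S$.

\begin{lemma}\label{decomposition}
Suppose that $f^{[L]}$ has a circuit of depth $\Delta$ and size $s\le L^t$, where $L\ge2$. Then $f=\sum_SF_S$, where $S$ ranges over the unbalanced sets and $F_S$ is a sum of at most $sd_0^{d_0}$ products $AB$ with $A\in\SM_S$ and $B\in\SM_{[d_0]\setminus S}$.
\end{lemma}
\begin{proof}
We evaluate in $\SM$ the circuit of Lemma~\ref{normal}. For an addition gate $Q$, let $\kappa_S(Q)$ be given by Lemma~\ref{cumulant} with $q_B=Q_B$. For a multiplication gate $g=\prod_jQ_j$, put $\kappa_S(g)=\sum_j\kappa_S(Q_j)$. The product of two elements of $\SM_S$ is zero when $S\ne\emptyset$. Hence $g=\prod_S(1+\kappa_S(g))$, that is,
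\begin{equation}\label{moments}
g_S=\sum_{\pi\vdash S}\prod_{B\in\pi}\kappa_B(g).
\end{equation}
Let $J$ be the ideal generated by the products $\prod_{B\in\pi}Q_B$ and $\prod_{B\in\pi}\kappa_B(g)$, for all these gates and all partitions $\pi$ of unbalanced sets. At most $sd_0^{d_0}$ generators belong to each unbalanced set. So it is enough to show that $f\in J$.

Number the addition levels from $0$ to $k$. We claim that $Q_S\in J$ whenever $Q$ is in addition level $i$ and $|S|>T_{2i}$. For $i=0$ these components are zero. Assume the claim for some $i<k$, and let $g$ be a product of gates $Q_j$ from that level.

First let $|S|>T_{2i+1}=bT_{2i}$, and consider the term of $\kappa_S(Q_j)$ indexed by a partition $\pi$. If a block is larger than $T_{2i}$, the term is in $J$ by induction. Otherwise there are two cases. If $b=p$ then $|\pi|>p$, and the coefficient $(|\pi|-1)!$ vanishes. If $b=t$, the term is a multiple of a generator by Lemma~\ref{unbalanced}. Hence $\kappa_S(g)\in J$.

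Next let $|S|>T_{2i+2}=tT_{2i+1}$, and consider a term of (\ref{moments}). If a block is larger than $T_{2i+1}$, we have just seen that the term is in $J$. Otherwise Lemma~\ref{unbalanced} applies. Hence $g_S\in J$, and the claim for $i+1$ follows by linearity.

Up to a nonzero scalar, $f$ is the component of the output gate on $[d_0]$. Since $d_0>T_{2k}$ we have $f\in J$.
\end{proof}

\begin{proposition}\label{lowprop}
Under the hypothesis of Lemma~\ref{decomposition},
\[
\log s\ge\frac{3\lambda t}{16}-\frac{32hd_0^2}{tT_0}-d_0\log d_0 .
\]
\end{proposition}
\begin{proof}
We view the coefficients of an element of $\SM_{[d_0]}$ as a tensor with one index for each end of each edge. Then $f$ is a tensor product of wires, one for each edge. Let $u_0,\ldots,u_{h-1}$ be an orthonormal basis of $\mathbb R^h$, and let $R=16d_0/(tT_0)>1$. Place the head end of each edge of colour $i$ at $Ru_i$, and its other end at $-Ru_i$. By (a) and (c), $H(f)=2RW$.

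Fix an unbalanced set $S$ and a colour $i$ with $|w_i(S)|\ge t/4$. Let $u=\pm u_i$, with the sign of $w_i(S)$. We form a tensor product of new wires as follows. For each index that belongs to a vertex of $S$, take a wire of the same dimension from its site to $u$. For each other index, take such a wire from its site to the origin. Finally take a wire of dimension $sd_0^{d_0}$ between $u$ and the origin.

Write $F_S=\sum_jA_jB_j$. Apply at $u$ the linear form whose coefficients are those of the $A_j$, and at the origin the form whose coefficients are those of the $B_j$, the last wire carrying $j$. The result is $F_S$. By (b), $H(F_S)$ is at most the total price of the new wires.

The indices carry $2W$ bits in all, and we compare the length of each of their wires with $R$. Wires to the origin have length exactly $R$. Wires of colour $i$ to $u$ have length $R-1$ or $R+1$, and together they save $\lambda|w_i(S)|$. Wires of other colours to $u$ have length $\sqrt{R^2+1}\le R+1/(2R)$. Therefore
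\[
H(F_S)\le2RW-\frac{\lambda t}4+\frac WR+\log s+d_0\log d_0 .
\]
There are at most $2^{d_0}$ sets $S$. The set $Y$ of sites $\pm Ru_i$ satisfies $\delta(Y)\le\sqrt{2\pi}\,R\sum_i\mathbb E|\gamma_i|=2hR$. So (d) gives
\[
2RW=H(f)\le\max_SH(F_S)+2hRd_0 .
\]
The proposition follows, since $W/R\le\lambda t/16$.
\end{proof}

\begin{theorem}\label{lowthm}
Let $\Delta\ge3$ be a constant and let $n$ be large enough. Assume that $d\le\log n$ if $\Delta=4$, and that $d\le\sqrt{\log n}$ otherwise. Over every field, $S_\Delta(n,d)\ge n^{\Omega(\tau_\Delta)}$.
\end{theorem}
\begin{proof}
Take $t=\lfloor\varepsilon\tau_\Delta\rfloor$, where $\varepsilon>0$ is a small constant depending only on $\Delta$. We may assume that $t\ge2$. By the definition of $\tau_\Delta$ we have $d_0\le2\varepsilon d$. Let $\lambda$ be the largest multiple of $d_0$ not exceeding $(\log n)/(4h)$. For small $\varepsilon$ we have $\lambda\ge(\log n)/(8h)$. With $L=\lfloor n^{1/4}\rfloor$, the polynomial $f^{[L]}$ has a circuit of size $O(d\sqrt n)\le n$.

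Consider a circuit of depth $\Delta$ and size $s$ for $f^{[L]}$. If $s>L^t$ we are done, so we may apply Proposition~\ref{lowprop}. Its two error terms add up to $O(hd_0^2)$. When $\Delta=4$ we have $T_0=t$ and $d_0\le2t^3$, and they add up to $O(d_0t)$. In both cases they are $O(\varepsilon ht\log n)$ by our assumption on $d$. For small $\varepsilon$ this is less than $\lambda t/16$, and so $\log s\ge\lambda t/8$.
\end{proof}

Theorem~\ref{main} now follows from Theorems~\ref{upperthm}, \ref{pthm}, \ref{zerothm} and~\ref{lowthm}.

\section{Depth Reduction for $\vp$ and $\vpzero$}\label{classes}

Recall that $(f_n)$ is in $\vp$ when its degree $d_n$ and its circuit size are polynomially bounded in $n$. It is in $\vpzero$ when it has circuits of polynomial size and formal degree with constants in $\{-1,0,1\}$.

\begin{corollary}\label{vpcor}
Fix a field $K$, a depth $\Delta\ge3$ and a function $\phi:\mathbb N\to[1,\infty)$. Let $\alpha=1/(\Delta-1)$ if $K$ has characteristic zero, and $\alpha=1/\lfloor\Delta/2\rfloor$ otherwise. The following are equivalent.
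\begin{itemize}
\item[(i)] Every $\vp$ family over $K$ has circuits of depth $\Delta$ and size $n^{O(\phi(d_n))}$.
\item[(ii)] $\phi(d)=\Omega(d^\alpha)$.
\end{itemize}
\end{corollary}
\begin{proof}
Theorem~\ref{upperthm} and Remark~\ref{anyfield} show that (ii) implies (i). If (ii) fails, choose a sequence $d_n\le\sqrt{\log n}$ along which $\phi(d_n)/d_n^\alpha$ tends to $0$. Theorem~\ref{lowthm} gives a $\vp$ family of degree at most $d_n$ that requires size $n^{\Omega(d_n^\alpha)}$. Adding the $d_n$-th power of a new variable makes the degree exactly $d_n$, and this contradicts (i).
\end{proof}

In positive characteristic and for $\Delta\le4$ we can use Theorem~\ref{pthm} in this proof, so that Theorem~\ref{price} is not needed. Replacing $n$ by a power of $n$, we then obtain a hard family for every polynomially bounded sequence $(d_n)$.

The constant-free version of Koiran's theorem turns a $\vpzero$ family into depth four circuits with integer constants. For such circuits the exponent cannot go below $\sqrt d$, although it drops to $d^{1/3}$ as soon as rational constants are allowed.

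\begin{corollary}
For every polynomially bounded sequence $(d_n)$ of positive integers there is a $\vpzero$ family of degree at most $d_n$ whose depth four circuits with integer constants, of any magnitude, have size $n^{\Omega(\sqrt{d_n})}$.
\end{corollary}
\begin{proof}
Take the polynomials from the proof of Theorem~\ref{pthm} with $p=2$, and with $n$ replaced by a suitable power of $n$. Their circuits use no constants and have formal degree at most $d_n$. A depth four circuit over $\mathbb Z$ can be reduced modulo $2$.
\end{proof}

\begin{remark}
The hard polynomials of Theorems~\ref{pthm} and~\ref{zerothm} have branching programs of polynomial size, so they are projections of determinants and of permanents of polynomial order~\cite{Valiant}. Over every fixed field, depth four circuits for the $n\times n$ determinant or permanent therefore have size $2^{n^{\Omega(1)}}$.
\end{remark}

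\end{document}
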